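\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{say}[thm]{}
\newtheorem{rem}[thm]{Remark}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}\newcommand{\fm}{\mathfrak m}
\newcommand{\dl}{d\log}
\DeclareMathOperator{\Br}{Br}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Trd}{Trd}\DeclareMathOperator{\End}{End}
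\DeclareMathOperator{\Hom}{Hom}

\begin{document}
\title[Irrationality of moduli of vector bundles]{Irrationality of the Moduli Spaces of Vector Bundles over Curves, Uniformly in the Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be a prime dividing both the rank and the degree. We prove that, over a very general curve of genus at least $\max(21,4p+4)$, the moduli space of vector bundles with fixed determinant is neither stably rational nor retract rational. The bound depends neither on the rank nor on the power of $p$ that divides it.
\end{abstract}

\maketitle
{\footnotesize\tableofcontents}

\section{Introduction}

\begin{say}
Fix a smooth projective complex curve $X$ of genus $g\ge2$ and a line bundle $L$ of degree $d$. Write $\cM(n,L)$ for the moduli space of semistable bundles of rank $n$ and determinant $L$, and put $h=\gcd(n,d)$.

For $d=ng$, Hu and Li [{\bf HL}, Theorems 1.4 and 5.8] obtain the general bundle from an elementary transformation of $\cO_X^{\oplus n}$ along a divisor in $|L|$. This makes $\cM(n,L)$ birational to a fibration over a projective space with rational fibres (see also [{\bf BB}]). They leave open whether the total space is rational, and they prove rationality for many coprime pairs $(n,d)$. King and Schofield later reduced every pair to the case treated by this model.
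\end{say}

\begin{thm}[{[{\bf KS}]}]\label{ks}
The space $\cM(n,L)$ is birational to $\cM(h,\cO_X)\times\mathbb A^{(n^2-h^2)(g-1)}$. In particular it is rational if $h=1$.
\end{thm}

\begin{say}
For $h>1$ the space is unirational, and for $g=h=2$ it is rational [{\bf NR}]. The published work known to us decides no other case. Twisted forms of the fibres of the Hu--Li model can fail to be retract rational [{\bf FR}], but this does not determine the behaviour of the total space. We show that one small prime factor of $h$ prevents stable rationality, however large $h$ is.
\end{say}

\begin{thm}\label{main}
Let $p$ be a prime, and let $X$ be a very general curve of genus
\[
g\ge\max(21,\,4p+4).
\]
Whenever $p$ divides both $n$ and $\deg L$, the following hold.
\begin{enumerate}
\item $\cM(n,L)$ is not retract rational, hence not stably rational.
\item Every generically finite dominant rational map from a projective space to $\cM(n,L)$ has degree divisible by $p$.
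\end{enumerate}
In each such genus there are also curves defined over $\overline{\mathbb Q}$ for which (1) and (2) hold for all these $n$ and $L$ simultaneously.
\end{thm}

\begin{cor}\label{cor}
Let $X$ be very general of genus $g\ge21$. Then $\cM(n,L)$ is not stably rational in each of the following cases:
\begin{enumerate}
\item $h$ is divisible by $2$ or by $3$;
\item $h>1$ and $g\ge4h+4$;
\item $h$ is composite and $g\ge4\sqrt h+4$.
\end{enumerate}
In particular, for $n\le g/4-1$ the space $\cM(n,L)$ is stably rational if and only if $\gcd(n,d)=1$.
\end{cor}

\begin{say}
The proof starts from the Hu--Li model. A point of it over a field $K$ gives a divisor $P$ on $X_K$ and a Brauer class $\alpha$ split by the points of $P$. For suitable $p$-adic fields $K$, we extract from $(\alpha,P)$ a two-form $\omega$ and functions $e_j$ over the residue field. They satisfy equations
\[
\cC(e_j\omega)=e_j^{q_j/p}\,\omega ,
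\]
where $\cC$ is the Cartier operator. These equations do not involve the index of $\alpha$, which is why the result is uniform in the rank. A degree count shows that a sufficiently general solution cannot move along a rational curve. Retract rationality would force it to move.

The use of characteristic $p$ to exclude free rational curves goes back to Koll\'ar [{\bf K1}]; Totaro [{\bf T}] applied such degenerations to stable rationality. Lemma \ref{path} is an elementary form of the specialization of $R$-equivalence [{\bf K2}]. The form $\omega$ is a version of Kato's refined Swan conductor [{\bf Ka}]. Equations of the displayed type define wound unipotent groups, and the work of Rosengarten [{\bf R}] suggested looking for their rigidity.
\end{say}

\begin{say}
In \S2 we set up the valued fields and choose the curve. \S3 translates retract rationality into a statement about pairs $(\alpha,P)$. \S4 proves the rigidity theorem in characteristic $p$, and \S5 derives the equations and constructs a general solution. \S6 proves Theorem \ref{main} and says what it leaves undecided.
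\end{say}

\begin{say}
Our notation is as follows.
\par\noindent $k=\mathbb C_p$, with valuation ring $O$, maximal ideal $\fm$ and residue field $\kappa$. As an abstract field, $k$ is isomorphic to $\mathbb C$.
\par\noindent $O_K$ and $\overline K$ are the valuation ring and the residue field of a valued field $K$. A bar denotes reduction.
\par\noindent $W_i$ is the group scheme of Witt vectors of length $i$, with Frobenius $F$ and Verschiebung $V$. We write $\mathbb Z_q=W(\mathbb F_q)$.
\par\noindent A curve is \emph{very general} if its moduli point lies on no proper subvariety of $M_g$ defined over $\mathbb Q$.
\end{say}

\section{Preliminaries}

\begin{defn}
A $k$-variety $Z$ is \emph{$p$-retract rational} (compare [{\bf Me}]) if some morphism $\Phi$ from an open subset of an affine space to $Z$ has a closed point of degree prime to $p$ in its generic fibre.
\end{defn}

This is a birational property, and it passes from $Z$ to $Z\times\mathbb A^1$. If (1) or (2) of Theorem \ref{main} fails, then $\cM(n,L)$ is $p$-retract rational.

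\begin{lem}\label{line}
A $p$-retract rational variety $Z$ has a dense open subset $U$ with the following property. For every field $K\supset k$ and every $z\in U(K)$, there are an extension $K'/K$ of degree prime to $p$ and a rational map $\gamma\colon\mathbb P^1_{K'}\dashrightarrow Z$, defined at $0$ and $\infty$, with $\gamma(0)=z$ and $\gamma(\infty)\in Z(k)$.
\end{lem}

\begin{proof}
Spread the closed point out to a finite flat cover of some $U$, mapping to the source of $\Phi$. Its fibre over $z$ has a point of degree prime to $p$. Join this point by a line to a $k$-point of the source, and apply $\Phi$.
\end{proof}

\begin{say}\label{gauss}
A \emph{Gauss field} is a finite unramified extension $K$ of the completion of $k(x_1,\dots,x_\nu)$ for the Gauss norm. Its value group is $|k^*|$, which is divisible. Hence an extension of $K$ of degree prime to $p$ is unramified, and is again a Gauss field.

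The derivations $x_i\partial/\partial x_i$ extend to $K$ and preserve $O_K$. We define differential forms over $K$ using these derivations, so that the $\dl x_i$ are a basis of the one-forms. A form is \emph{integral} if its coefficients in the resulting basis lie in $O_K$. Integral forms reduce to forms on $\overline K/\kappa$.

Let $M$ be the group of integral two-forms, modulo $p$ and modulo differentials of integral one-forms. The ring $O_K/p$ is ind-\'etale over $(O/p)[x_1^{\pm1},\dots,x_\nu^{\pm1}]$. We use two standard consequences.
\begin{enumerate}
\item Let $\cC^{-1}$ raise the coefficients of a form to the $p$-th power. Modulo $p$ and exact forms, it fixes every product of forms $\dl f$ with $f\in O_K^*$.
\item $M$ is flat over $O/p$, and $M/\fm M=\Omega^2_{\overline K}/d\Omega^1_{\overline K}$.
\end{enumerate}
For (2), note that the monomials with exponents in $[0,p-1]$ are a basis of $O_K/p$ over the subring generated by $O/p$ and the $p$-th powers. The de Rham complex is therefore the tensor product of this flat subring with a complex of $\mathbb F_p$-vector spaces.

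For $c\in k^*$, let $|\cdot|_c$ be the Gauss norm on $K(t)$ in the variable $\tau=t/c$. The completion $K_c$ is a Gauss field with residue field $\overline K(\tau)$.
\end{say}

\begin{lem}\label{path}
Let $f_i\in K(t)$ be finitely many functions, regular at $0$, with $|f_i(0)|\le1$. Suppose one of them is regular at $\infty$ and satisfies $|f_i(\infty)-f_i(0)|=1$. Then there is $c\in k^*$ such that all $|f_i|_c\le1$, the reductions $\bar f_i\in\overline K(\tau)$ are regular at $0$ with values $\overline{f_i(0)}$, and not all $\bar f_i$ are constant.
\end{lem}

\begin{proof}
For $f\ne0$, the function $\log|f|_c$ of $\log|c|$ is continuous and piecewise affine, with finitely many pieces. If $|f|_c=1$, its slope just to the left of $\log|c|$ is the order of $\bar f$ at $\tau=0$. Both facts follow from the Newton polygons of the numerator and denominator.

The maximum of the $|f_i-f_i(0)|_c$ tends to $0$ with $|c|$, and is at least $1$ for large $|c|$. Take the least $|c|$ at which it equals $1$; this number lies in the divisible group $|k^*|$. A function attaining the maximum there has positive left slope. Its reduction is thus nonzero and vanishes at $0$.
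\end{proof}

\begin{say}\label{blocks}
For $s\in\{2,3\}$ and $q=p^s$ we fix a principally polarized abelian scheme $\cA_s$ over $O$.

Let $\cA_2$ be an elliptic curve with complex multiplication by the integers of an imaginary quadratic field in which $p$ is inert.

For $\cA_3$, take the compositum of a totally real cubic field in which $p$ is inert and an imaginary quadratic field in which $p$ splits. The $p$-adic completion of its ring of integers is $\mathbb Z_q\times\mathbb Z_q$. Choose a CM type with one embedding through the first factor and two through the second. The corresponding abelian threefold has a polarization of degree prime to $p$, because a purely imaginary element has the same valuation at both primes. Let $\cA_3$ be a principally polarized threefold isogenous to it by an isogeny of degree prime to $p$. Both $\cA_2$ and $\cA_3$ have good reduction over $O$, since they have complex multiplication.

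In both cases $\mathbb Z_q$ acts on a direct factor of $\cA_s[p^\infty]$ of dimension one and height $s$. This factor is a Lubin--Tate group [{\bf LT}]. Over $O$ it has a coordinate $T$ with logarithm $\sum_{i\ge0}T^{q^i}/p^i$. Its nonzero torsion points satisfy $|T|\ge|p|^{1/(q-1)}$.

Put $r=N=7$ if $p\le3$. Put $r=p+2$ and $N=2p$ if $p\ge5$. Then
\begin{equation}\label{numbers}
N\ge2p,\qquad (r+1)(p-1)\ge p^2+p+2,
\end{equation}
and $3r+(N-r)=\max(21,4p+4)$. Set $s_j=3$ for $1\le j\le r$ and $s_j=2$ for $r<j\le N$. Let $q_j=p^{s_j}$, and let $\cG_j$ be the Lubin--Tate factor of $\cA_{s_j}$.
\end{say}

\begin{defn}
A smooth projective curve $X$ over $k$ is \emph{special} if its Jacobian extends to an abelian scheme $\cJ$ over $O$ which, modulo $p^3$, has $\prod_{j=1}^N\cA_{s_j}$ as a direct factor.
\end{defn}

\begin{lem}\label{exist}
In every genus $g\ge\max(21,4p+4)$ there are very general special curves, and there are special curves defined over $\overline{\mathbb Q}$.
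\end{lem}

\begin{proof}
Every principally polarized abelian threefold over $k$ is the Jacobian of a stable curve of compact type [{\bf OU}]. Form a chain of $r$ such curves for $\cA_3$ and $g-3r$ copies of $\cA_2$. The Jacobian of its stable model over $O$ is $\cA_3^r\times\cA_2^{g-3r}$.

The stack of stable curves is smooth over $\mathbb Z$. In an \'etale chart, the curves over $O$ congruent to this model modulo $p^3$ therefore form a ball of dimension $3g-3$. Every smooth generic fibre in the ball is special. The ball contains points with algebraically independent coordinates, and a Zariski dense set of points with algebraic coordinates.
\end{proof}

From now on $X$ is special, $x_0\in X(k)$ is a base point, and $p\mid h$.

\begin{lem}\label{witt}
For each $j$, with $s=s_j$, there are a commutative extension
\[
0\longrightarrow W_{s+1}\longrightarrow\widetilde\cJ_j\longrightarrow\cJ\longrightarrow0
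\]
over $O$, a unit $u_j\in O$, and a homomorphism $\rho_j\colon\widetilde\cJ_j\to W_2$ defined modulo $p^2$, with the following properties.
\begin{enumerate}
\item $\rho_j(w)=F^{s-1}w-V(u_jw_0)$ for $w=(w_0,\dots,w_s)\in W_{s+1}$.
\item For a suitable section $\sigma$ of the extension near the origin, the first component of $\rho_j\sigma$ vanishes on $\cG_i$ for $i\ne j$. On $\cG_j$ it equals $c_jT+\cdots$, with $c_j$ a unit.
\end{enumerate}
\end{lem}

\begin{proof}
For an abelian scheme $\cA$ over $O$ or $O/p^2$, every class in $H^1(\cA,W_i)$ is the class of a commutative extension. Such classes lift to $W_{i+1}$, and they lift from $O/p^2$ to $O$. Indeed, $W_i$ is a direct factor of the group of truncated power series with constant term $1$. These assertions then follow from the Barsotti--Weil formula and the smoothness of the dual abelian scheme.

Take $\cA=\cA_s\otimes O/p^2$, and consider only the part of its cohomology cut out by the factor $\mathbb Z_q$ of \ref{blocks}. The group $\mu_{q-1}\subset\mathbb Z_q^*$ acts on $H^1_{\rm dR}$ by $s$ distinct characters $\chi,\chi^p,\dots,\chi^{p^{s-1}}$. Number them so that the last occurs in $H^0(\Omega^1)$ and the others occur in $H^1(\cO)$.

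Lift a generator $\gamma_0$ of the $\chi$-eigenspace of $H^1(\cO)$ to $\gamma\in H^1(W_{s+1})$, in the eigenspace of the Teichm\"uller character $[\chi]$. Then $F^{s-1}\gamma\in H^1(W_2)$ has character $[\chi^{p^{s-1}}]$, so its image in $H^1(\cO)$ is zero. Since $[a]V(x)=V(a^px)$ and $\chi^q=\chi$, we get
\[
F^{s-1}\gamma=V(u\gamma_0)\qquad\text{for some }u\in O.
\]
The pushout of the extension $\gamma$ along the map in (1) is therefore split. This gives $\rho$.

On the special fibre, our part of $H^1(W)$ is the Dieudonn\'e module $\bigoplus_{i\in\mathbb Z/s}D_i$ of the Lubin--Tate factor. Here $D_i$ has rank one and character $[\chi^{p^i}]$, and the quotient by $V^m$ is the corresponding part of $H^1(W_m)$ (see [{\bf S, O}]). For $i\ne s-1$ we thus have $VD_{i+1}=pD_i$ and $FD_i=D_{i+1}$, while $VD_0=D_{s-1}$. It follows that $F^{s-1}\bar\gamma\ne0$ in $H^1(W_2)$, so $u$ is a unit. It also follows that $F^{s-2}\bar\gamma_0\ne0$ in $H^1(\cO)$.

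Let $\sigma$ be a local section and $f$ the first component of $\rho\sigma$. On the special fibre, changing $\sigma$ changes $f$ by a $p^{s-1}$-th power. So the forms $df$ glue to a regular one-form. It corresponds to $F^{s-2}\bar\gamma_0$ under the functorial isomorphism
\[
H^0(d\cO)\cong\ker\bigl(F\colon H^1(\cO)\to H^1(\cO)\bigr).
\]
Hence it is nonzero and lies in our part of $H^0(\Omega^1)$. It therefore generates the cotangent space of the Lubin--Tate factor.

Normalize $\sigma(0)=0$ and pull everything back along the $j$-th projection of $\cJ\otimes O/p^2$. Finally lift the extension to $\cJ$, and lift $\sigma$ on an affine neighbourhood of the origin.
\end{proof}

\section{A birational model and its Brauer class}

\begin{say}
Let $\ell\ge2gh$ be a multiple of $h$. Every stable bundle $\mathcal E$ of rank $h$ and determinant $\cO_X(\ell x_0)$ is globally generated and has $H^1(\mathcal E)=0$. Let $\cQ$ be the variety of pairs $(\mathcal E,H)$, where $H\subset H^0(\mathcal E)$ has dimension $h$ and $H\otimes\cO_X\to\mathcal E$ degenerates along a reduced divisor $P\in|\ell x_0|$.

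By Bertini's theorem, $\cQ$ is dense in a twisted Grassmann bundle over the stable locus. The algebra $\End H^0(\mathcal E)$ is Brauer equivalent to $\End(\mathcal E_{x_0})$, so its index divides $h$. The generic fibre of the bundle is therefore a Grassmannian of subspaces of a vector space over a division algebra, and is rational. By Theorem \ref{ks}, $\cQ$ is stably birational to $\cM(n,L)$.

The algebras $\End H$ descend to an Azumaya algebra of degree $h$ on $\cQ$. It splits at each point $x$ of $P$, since the kernel of $H\to\mathcal E_x$ is a line. We say that a reduced divisor $P$ over $K$ \emph{splits} $\alpha\in\Br(K)$ if all its residue fields do.
\end{say}

\begin{prop}\label{model}
Suppose $\cM(n,L)$ is $p$-retract rational. Then there is a dense open set $\Sigma\subset|\ell x_0|$ of reduced divisors with the following property. Let $K\supset k$ be a field, and let $P\in\Sigma(K)$ split a class $\alpha\in\Br(K)$ of index dividing $h$. After an extension of $K$ of degree prime to $p$, there are a reduced divisor $P(t)\in|\ell x_0|(K(t))$ and a class $\alpha(t)\in\Br(K(t))[h]$ such that
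\begin{enumerate}
\item $P(t)$ splits $\alpha(t)$, and $P(0)=P$;
\item $\alpha(t)$ is unramified at $0$ and $\infty$, with $\alpha(0)=\alpha$ and $\alpha(\infty)=0$.
\end{enumerate}
\end{prop}

\begin{proof}
Some $\cQ\times\mathbb A^m$ is $p$-retract rational. Apply Lemma \ref{line} to it, restrict to a general slice and project. We obtain a dense open $U\subset\cQ$ with the property stated in that lemma. Let $\Sigma$ be a dense open subset of its image in $|\ell x_0|$.

A basis of $H$ gives an elementary transformation
\[
0\longrightarrow\mathcal E^*\longrightarrow\cO_X^{\oplus h}\longrightarrow\cO_P\longrightarrow0 .
\]
As in [{\bf HL}, \S4], this identifies the $PGL_h$-torsor of projective bases of $H$ with an open subset of the variety of divisors $P$ equipped with a point of $\mathbb P^{h-1}$ at each $x\in P$.

Twist the fibre over the given $P$ by an algebra of degree $h$ and class $\alpha$. Since $P$ splits $\alpha$, the result is a product of Weil restrictions of projective spaces, whose $K$-points are dense. One of them maps to a point $z\in U(K)$ with divisor $P$ and Brauer class $\alpha$. Pull back the divisor and the Azumaya algebra along the curve $\gamma$ of Lemma \ref{line}. We have $\alpha(\infty)=0$ because $\Br(k)=0$.
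\end{proof}

\section{Rigidity in characteristic $p$}

In this section fields are finitely generated over $\kappa$. Forms and derivations are taken over $\kappa$.

\begin{defn}
A \emph{system} over a field $E$ consists of a nonzero form $\omega\in\Omega^2_E$ and elements $e_1,\dots,e_N\in E$ with $de_1\wedge de_2\ne0$, such that $\omega$ and all $e_j\omega$ are closed and
\begin{equation}\label{cartier}
\cC(\omega)=\omega,\qquad \cC(e_j\omega)=e_j^{q_j/p}\,\omega\quad(1\le j\le N).
\end{equation}
\end{defn}

\begin{say}\label{psi}
Put $e_0=1$, $q_0=p^3$ and $y_j=e_j^{1/p}$. Since $de_j\wedge\omega=0$, the form $\omega$ is a multiple of $de_1\wedge de_2$, and every $e_j$ lies in $E^p(e_1,e_2)$. So the field $R=E(y_1,y_2)$ has degree $p^2$ over $E$ and contains all $y_j$. Define an $E$-linear map $\lambda\colon R\to E$ by
\[
\cC(f^p\omega)=\lambda(f)\,\omega .
\]
Then $\lambda(y_j)=y_j^{q_j}$ for $0\le j\le N$.

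Let $\partial$ be a derivation of $R$ preserving $E$. The map $\partial\circ\lambda-\lambda\circ\partial$ is $E$-linear, so it equals $f\mapsto\lambda(\theta f)$ for a unique $\theta=\theta(\partial)\in R$. We have $\lambda(\partial y_j+\theta y_j)=\partial(y_j^{q_j})=0$. Thus
\[
\Psi(\partial)=\bigl(\partial y_j+\theta(\partial)y_j\bigr)_{0\le j\le N}
\]
defines an $E$-linear map to $(\ker\lambda)^{N+1}$. We call the system \emph{versal} if $\Psi$ is surjective. This property is preserved by finite separable extensions of $E$.
\end{say}

\begin{thm}\label{rigid}
Let $(\omega,e_j)$ be a system over $E=S(t)$. Suppose that $\omega$ and the $e_j$ are regular at $t=0$, and restrict there to a versal system over $S$. Then $\omega\in\Omega^2_S$ and all $e_j\in S$.
\end{thm}

\begin{proof}
Let $\Gamma=\mathbb P^1_S$, and let $\cB$ be the integral closure of $\cO_\Gamma$ in $R$. It is a vector bundle of rank $p^2$ on $\Gamma$. Sums over closed points $Q\in\Gamma$ are always weighted by $\deg Q$.

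\smallskip\noindent\emph{Step 1: local description.}
Let $A=\cO_{\Gamma,Q}$ and $B=\cB_Q$. Extend the normalized valuation $v$ of $A$ to $R$. The rings $A^p\subset B^p\subset A$ are discrete valuation rings. By [{\bf KN}], a regular local ring which is finite over a regular subring containing its $p$-th powers has a $p$-basis over that subring. Apply this to both inclusions. We get
\[
B=A[x,y]/(x^p-a,\ y^p-b),
\]
where $da,db$ are part of a basis of $\Omega^1_A$. Since $\omega$ is closed, $\omega=\beta^p\,da\wedge db$ with $\beta\in R$. Let $o=o_Q=p\,v(\beta)$ be the order of $\omega$ at $Q$.

Let $\lambda_0$ extract the coefficient of $(xy)^{p-1}$. It generates the $B$-module $\Hom_A(B,A)$, and
\begin{equation}\label{local}
\lambda(f)=\lambda_0(\beta^{1-p}f).
\end{equation}
For $f\ne0$, the fractional ideal $\lambda_0(fB)$ has valuation $\lfloor v(f)\rfloor$.

The sheaf $\cT$ of derivations of $\cO_\Gamma$ is the sum of $\cO(2)$ and a trivial bundle. Let $\cF\subset\cT$ be the subbundle of corank two killing $\cB^p$. Put $\delta=\deg(\cT/\cF)\ge0$. As $\omega$ is a rational section of $\det(\cT/\cF)^*$,
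\begin{equation}\label{sumo}
\textstyle\sum_Q o_Q=-\delta .
\end{equation}
Put $\mu=\deg\cB$. By \eqref{local}, $\lambda$ identifies $\cB^*$ with the lattice whose stalks are $\beta^{p-1}B$. Hence $-\mu=\mu+p(p-1)\delta$, that is,
\begin{equation}\label{mu}
\mu=-p(p-1)\delta/2 .
\end{equation}

Let $\cD$ be the sheaf of derivations of $\cB$ preserving $\cO_\Gamma$. The local description gives an exact sequence
\[
0\longrightarrow\cV\longrightarrow\cD\longrightarrow\cF\longrightarrow0,
\]
where $\cV$ is locally free over $\cB$ on $\partial_x,\partial_y$. The element $\beta\,dx\wedge dy\in\Omega^2_{R/E}$ does not depend on $x,y$. It is a rational section of the dual of $\det_\cB\cV$, and its divisor has degree $\sum_Qp\,o_Q=-p\delta$. So, as a bundle on $\Gamma$, $\cV$ has degree $p\delta+2\mu$.

\smallskip\noindent\emph{Step 2: the sheaf $\cI=\Psi(\cD)$ has full rank in $(\ker\lambda)^{N+1}$.}
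At $t=0$ we may take $a=e_1$ and $b=e_2$. Then $B/tB$ is the field attached to the restricted system, and $\beta$ is a unit. Since $da,db,dt$ are part of a basis of $\Omega^1_A$, every derivation of $B/tB$ preserving $S$ lifts to an element of $\cD_0$ killing $t$. On these lifts $\Psi$ is integral and reduces to the map $\Psi$ of the restricted system. That map has full rank by hypothesis.

\smallskip\noindent\emph{Step 3: a lower bound for $\deg\cI$.}
The map $\Psi$ is injective on $\cV$, because $\Psi(\partial)=0$ gives first $\theta=0$ and then $\partial y_j=0$. So $\cI$ is an extension of some quotient $\cF/\cF'$ by $\cV$. The sheaf $\cT/\cF'$ is globally generated, so $\deg(\cF/\cF')\ge-\delta$. Therefore
\begin{equation}\label{lower}
\deg\cI\ge(p-1)\delta+2\mu .
\end{equation}

\smallskip\noindent\emph{Step 4: an upper bound for $\deg\cI$.}
Let $\cB_j=\cB+y_j\cB$ and $\cK_j=\cB_j\cap\ker\lambda$. At $Q$ put
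\[
a_j=\max(0,-v(e_j)),\qquad b_j=\Bigl\lceil\frac{(p-1)o+a_j}{p}\Bigr\rceil .
\]
The quotient $\cB_j/\cB$ has length $pa_j$ at $Q$. By \eqref{local}, $\lambda(\cB_j)$ has valuation $-b_j$ there. Hence
\[
\textstyle\deg\cK_j=\mu-\sum_Q(b_j-pa_j).
\]

For $\partial\in\cD_Q$, the map $\partial\circ\lambda_0-\lambda_0\circ\partial$ lies in $\Hom_A(B,A)$. So $\theta(\partial)\in\partial\beta/\beta+B$, and
\[
\Psi(\partial)_j\equiv\partial(\beta y_j)/\beta\pmod{\cB_{j,Q}}.
\]
Let $\varpi$ be a uniformizer of $B$, chosen in $A$ if the ramification index is $1$. Let $m_j$ be the $\varpi$-adic order of $\beta y_j$. Modulo $\prod_j\cB_{j,Q}$,
\[
\Psi(\partial)\equiv\frac{\partial\varpi}{\varpi}\,(m_jy_j)_j .
\]
This class depends only on $\partial\varpi$ modulo $\varpi$. If the ramification index is $p$, then $B/\varpi B$ has length $p$ over $A$. If it is $1$, then $\partial\varpi\in A$ and $A/\varpi A$ has length $1$. So $\cI/(\cI\cap\prod_j\cK_j)$ has length at most $p$ at $Q$.

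The equations $\lambda(y_j)=e_j^{q_j/p}$, including $\lambda(1)=1$, give $pb_j\ge q_ja_j$. Also $pb_j\le(p-1)(o+1)+a_j$. Thus
\begin{equation}\label{poles}
b_j\ge(q_j/p)\,a_j\ge pa_j,\qquad (q_j-1)a_j\le(p-1)(o+1).
\end{equation}
In particular $o\ge-1$. If $o\le0$, then all $a_j$ and $b_j$ vanish. If $o=0$, then $\beta$ is a unit and the $y_j$ are integral, so the length above is zero.

Write $G_Q=\sum_{j=0}^N(b_j-pa_j)$. By \eqref{sumo}, the points with $o=-1$ have total degree $\delta+\sum_{o_Q\ge1}o_Q$. Using Step 2, we obtain
\begin{equation}\label{upper}
\deg\cI\le(N+1)\mu+p\delta-\sum_{o_Q\ge1}\bigl(G_Q-p(o_Q+1)\bigr).
\end{equation}

\smallskip\noindent\emph{Step 5: $G_Q>p(o+1)$ whenever $o\ge1$.}
Put $m=p^2+p+1$. Every term of $G_Q$ is nonnegative. We use \eqref{numbers} and \eqref{poles} in three cases.

If $o<p$, then all $a_j=0$ and all $b_j=o$. So $G_Q=(N+1)o>2po\ge p(o+1)$.

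If $p\le o\le m-2$, then $a_j=0$ for $j\le r$. So
\[
G_Q\ge(r+1)(p-1)o/p>(p+1)o\ge p(o+1).
\]

Suppose $o\ge m-1$. For $1\le j\le r$, add $p+1$ times the inequality $b_j\ge p^2a_j$ to $p$ times the inequality $pb_j\ge(p-1)o+a_j$. This gives $b_j-pa_j\ge p(p-1)o/m$. Moreover
\[
b_0\ge\frac{(p-1)o}{p}=\frac{p(p-1)o}{m}+\frac om\Bigl(p-\frac1p\Bigr).
\]
Since $o/m\ge6/7$, it follows that
\[
G_Q\ge po+\frac om\Bigl(2p-\frac1p\Bigr)>p(o+1).
\]

\smallskip\noindent\emph{Step 6: conclusion.}
Combining \eqref{mu}, \eqref{lower} and \eqref{upper} gives
\[
\Bigl(\frac{(N-1)p(p-1)}2-1\Bigr)\delta+\sum_{o_Q\ge1}\bigl(G_Q-p(o_Q+1)\bigr)\le0 .
\]
By Step 5, $\delta=0$ and no $o_Q$ is positive. By \eqref{sumo}, all $o_Q$ vanish, and then so do all $a_j$. Thus $\omega$ and the $e_j$ are regular on all of $\mathbb P^1_S$. They are therefore constant.
\end{proof}

\section{The system attached to a Brauer class and a divisor}

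\begin{say}\label{omega}
Fix a primitive $h$-th root of unity in $k$. By the Merkurjev--Suslin theorem [{\bf MS}], $\Br(K)[h]\cong K_2(K)/h$ for every field $K\supset k$. Let $K$ be a Gauss field, and let $\xi\in K_2(K)$ represent $\alpha\in\Br(K)[h]$. Put
\[
\omega=\frac ph\,\dl\xi,\qquad\text{where }\dl\{f,f'\}=\dl f\wedge\dl f'.
\]
As $K^*=k^*O_K^*$, all forms $\dl f$ are integral. So changing $\xi$ changes $\omega$ by $p$ times an integral form. We call $\alpha$ \emph{admissible} if $\omega$ is integral and $\bar\omega\ne0$.
\end{say}

\begin{lem}\label{trace}
Let $\alpha$ be admissible, let $K'$ be a finite \'etale $K$-algebra splitting $\alpha$, and let $f\in K'$ be integral. Then the elements $t_i=\Tr(f^i)/p$, $i\ge1$, lie in $O_K$. In the group $M$ of \ref{gauss},
\[
t_1^p\,\cC^{-1}\omega=t_p\,\omega,\qquad t_p^p\,(\cC^{-1}\omega-\omega)=0 .
\]
\end{lem}

\begin{proof}
Let $\phi\in1+TO_K[T]$ be the norm of $1-Tf$. The element $\xi$ becomes divisible by $h$ over $K'$. By the projection formula, $\{\phi\}\cdot\xi$ is divisible by $h$ in the Milnor group $K_3(K(T))$. Therefore
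\[
\psi=\dl\phi\wedge\omega/p
\]
is an integer combination of forms $\dl f_1\wedge\dl f_2\wedge\dl f_3$. We may take the $f_i$ to be polynomials of Gauss norm one.

In particular $\phi\psi$ is a polynomial form with integral coefficients. So the expansion of $\psi$ in powers of $T$ is integral. Its coefficient of $T^i\dl T$ is $-t_i\omega$, whence $t_i\in O_K$.

A polynomial of Gauss norm one is invertible in $(O_K/p)((T))$, since its coefficients below the first unit coefficient are nilpotent. By \ref{gauss}(1), $\cC^{-1}\psi-\psi$ is exact over this ring. In an exact form, the coefficient of $T^{pi}\dl T$ is exact. Thus $t_i^p\,\cC^{-1}\omega=t_{pi}\,\omega$ in $M$.

It remains to see that $t_{p^2}\equiv t_p^p$ modulo $p$. The traces of $f,f^p,f^{p^2}$ are the ghost components of the sum $(w_0,w_1,w_2)\in W_3(O_K)$ of the Teichm\"uller lifts of the conjugates of $f$. Since $w_0\in pO_K$, we get $t_p\equiv w_1$ and $t_{p^2}\equiv w_1^p$ modulo $p$.
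\end{proof}

\begin{say}\label{cycles}
Let $\alpha$ be admissible. Let $Z$ be a finite \'etale $K$-scheme splitting $\alpha$, with a map to $\cJ_K$ under which its geometric points $z_i$ sum to zero. A reduced divisor $P\in|\ell x_0|(K)$ splitting $\alpha$ is an example, through $x\mapsto x-x_0$.

Choose an affine open $\cU\subset\cJ$ containing the reductions of the $z_i$, and a section $\sigma$ of $\widetilde\cJ_j$ over $\cU$. The sum $\sum_i\sigma(z_i)$ is Galois invariant and maps to zero in $\cJ$. So it is a Witt vector $w\in W_{s_j+1}(O_K)$. Fix $\pi_j\in O$ with $(\pi_j^{q_j-1}/p)^p=-u_j$, and put
\[
e_j(Z)=w_0/\pi_j^p .
\]
Changing $\sigma$ changes $w_0$ by the trace of an integral function on $Z$. By Lemma \ref{trace}, this trace lies in $pO_K$. Since $|p|<|\pi_j|^p$, the class of $e_j(Z)$ modulo $\fm O_K$ is well defined.

We drop the index $j$ for a moment. Lift $\rho\sigma$ to a pair of functions $(f,f')$ on $\cU$. Compare the ghost components of the two sides of $\rho(w)=\sum_i\rho\sigma(z_i)$. With $\eta=w_1^{q/p^2}$, we find modulo $p^2$ that
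\[
\Tr f\equiv w_0^{q/p}+p\eta,\qquad \Tr f^p+p\Tr f'\equiv w_0^q+p\eta^p-puw_0 .
\]
All these traces lie in $pO_K$. Hence $w_0^{q/p}\in pO_K$ and $w_0^q\in p^2O_K$. Divide both congruences by $p$ and raise the first to the $p$-th power. With $e=e(Z)$ and $t_i=\Tr(f^i)/p$, this gives
\begin{equation}\label{ghost}
t_1^p\equiv\eta^p-u\pi^pe^q,\qquad t_p\equiv\eta^p-u\pi^pe\pmod p .
\end{equation}
\end{say}

\begin{prop}\label{structure}
In the situation of \ref{cycles}, suppose that all $e_j=e_j(Z)$ are integral and that $d\bar e_1\wedge d\bar e_2\ne0$. Then $(\bar\omega,\bar e_j)$ is a system over $\overline K$.
\end{prop}

\begin{proof}
Let $\Delta=\cC^{-1}\omega-\omega\in M$. First take $j=1$. Since $\bar e_1$ is not a $p$-th power, the second congruence in \eqref{ghost} gives $|t_p|\ge|\pi_1|^p$. By Lemma \ref{trace}, $\pi_1^{p^2}\Delta=0$. As $M$ is flat over $O/p$, we get $\Delta\in(p/\pi_1^{p^2})M$.

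For every $j$ we have
\[
1-\frac{p^2}{p^3-1}>\frac p{q_j-1}.
\]
For $q_j=p^3$ this says $p^3-1>p^2+p$. The value $q_j=p^2$ occurs only for $p\ge5$, where both fractions are less than $1/2$. Hence $\Delta\in\pi_j^p\fm M$ for all $j$.

Now substitute \eqref{ghost} into $t_1^p\,\cC^{-1}\omega=t_p\,\omega$. For each $j$ we obtain
\[
u_j\pi_j^p\bigl(e_j^{q_j}\,\cC^{-1}\omega-e_j\omega\bigr)=\eta^p\Delta\in\pi_j^p\fm M .
\]
By flatness, the expression in brackets lies in $\fm M$. Modulo exact forms on $\overline K$ we thus have $\bar\omega=\cC^{-1}\bar\omega$ and $\bar e_j\bar\omega=\cC^{-1}(\bar e_j^{\,q_j/p}\bar\omega)$. So these forms are closed and satisfy \eqref{cartier}.
\end{proof}

\begin{prop}\label{test}
Let $\ell=2ghpN$, and let $\Sigma\subset|\ell x_0|$ be a dense open set of reduced divisors. There are a Gauss field $K$, an admissible class $\alpha\in\Br(K)$ of index $p$, and a divisor $P\in\Sigma(K)$ splitting $\alpha$, such that the $e_j(P)$ are integral and $(\bar\omega,\bar e_j(P))$ is a versal system.
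\end{prop}

\begin{proof}
\emph{The algebra.} Let $I$ be the set of nonzero pairs in $\{0,\dots,p-1\}^2$. Start with the Gauss field $K$ in the variables $a$, $b$ and $v_{j\iota}$, where $1\le j\le N$ and $\iota\in I$. Let $D$ be the symbol algebra of degree $p$ whose class $\alpha$ corresponds to $(h/p)\{a,b\}$. It has generators $x,y$ with $x^p=a$ and $y^p=b$, which commute up to a primitive $p$-th root of unity. Here $\omega=\dl a\wedge\dl b$.

Write $\mathbf x^\iota=x^{\iota_1}y^{\iota_2}$. The order with basis $1$ and the $\mathbf x^\iota$ reduces to the field $R=\overline K(a^{1/p},b^{1/p})$. So $D$ is a division algebra and this order is its valuation ring. The map $\Trd/p$ extracts the coefficient of $1$.

\smallskip\noindent\emph{The cycle.} Put
\[
Y_j=\pi_j\Bigl(v_{j0}+\sum_{\iota\in I}v_{j\iota}\mathbf x^\iota\Bigr),
\]
with $v_{j0}$ an unknown. Then $\Trd(\log_{\cG_j}Y_j)/(p\pi_j)$ is a restricted power series in $v_{j0}$ over $O_K$. Its reduction has the form $v_{j0}+cv_{j0}^{q_j}+c'$, which is separable. By Hensel's lemma it has an integral root after an unramified extension of $K$. Make these extensions and choose these roots.

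The field $K_j=K(Y_j)\subset D$ has degree $p$ and splits $\alpha$. The sum in $\cG_j$ of the conjugates of $Y_j$ has logarithm zero, so it is a torsion point. The conjugates of $Y_j/\pi_j$ all have the same reduction, so this sum has absolute value less than $|\pi_j|$. By \ref{blocks}, it is zero.

Choose $z_j\in\cJ(O_{K_j})$ congruent modulo $p^3$ to the point $Y_j$ of $\cG_j$. The point $\sum_j\Tr_{K_j/K}z_j$ vanishes modulo $p^3$. By the logarithm, it equals $pz$ for some $z\in\cJ(O_K)$ vanishing modulo $p^2$. Replace $z_1$ by $z_1-z$. The $z_j$ now define a scheme $Z=\coprod_j\operatorname{Spec}K_j$ as in \ref{cycles}.

\smallskip\noindent\emph{Its system.} Compute $e_j=e_j(Z)$ with the section of Lemma \ref{witt}(2). Modulo $p^2$, the function $f$ is zero on $K_i$ for $i\ne j$, and is $c_jY_j+\cdots$ on $K_j$. Hence $|t_1|\le|\pi_j|$, and $t_p/\pi_j^p$ is integral with reduction $\overline{(c_jY_j/\pi_j)}{}^{\,p}$. Subtracting the two congruences \eqref{ghost} shows that $e_j-e_j^{q_j}$ is integral. So $e_j$ is integral. The second congruence then gives
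\[
y_j=\bar e_j^{\,1/p}\in c_j'\sum_{\iota\in I}v_{j\iota}\mathbf x^\iota+\overline K,\qquad c_j'\in\kappa^* .
\]
The Jacobian of $(y_1,y_2)$ with respect to $(x,y)$ is a nonzero polynomial in the $v_{j\iota}$. So $d\bar e_1\wedge d\bar e_2\ne0$, and Proposition \ref{structure} gives a system.

For this system $\lambda$ extracts the coefficient of $1$, and $\ker\lambda$ has the basis $\mathbf x^\iota$, $\iota\in I$. Extend $\partial/\partial v_{j\iota}$ to $R$ so that it kills $x$ and $y$. It has $\theta=0$. Its image under $\Psi$ is $c_j'\mathbf x^\iota$ in position $j$ and zero elsewhere, since the image lies in $(\ker\lambda)^{N+1}$. These vectors span $0\oplus(\ker\lambda)^N$.

For $\phi\in R$, the derivations $\phi\,x\partial_x$ and $\phi\,y\partial_y$ have $\theta=x\partial_x\phi$ and $\theta=y\partial_y\phi$. These values span $\ker\lambda$, and $\theta$ is the component of $\Psi$ in position $0$. Thus the system is versal.

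\smallskip\noindent\emph{The divisor.} Choose a general effective divisor $P_j$ on $X_{K_j}$ in the class $z_j+2gh\,x_0$. Let $P$ be the sum of all the conjugates of all the $P_j$. It is a reduced member of $|\ell x_0|(K)$, and it splits $\alpha$.

For each of our extensions, $\sum_{x\in P_j}\sigma(x)-\sigma(z_j)$ is a Witt vector over $O_{K_j}$. So the components $w_0$ for $P$ and for $Z$ differ by traces from the rings $O_{K_j}$, which lie in $pO_K$. Hence $P$ and $Z$ have the same system.

Finally, $K$-points of $|\ell x_0|$ close to $P$ are Zariski dense. They have the same \'etale algebra by Krasner's lemma, and the same $\bar e_j$ by continuity. So we may move $P$ into $\Sigma(K)$.
\end{proof}

\section{Proof of the theorem and some remarks on rationality}

\begin{thm}\label{special}
If $X$ is special and $p\mid h$, then $\cM(n,L)$ is not $p$-retract rational.
\end{thm}

\begin{proof}
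Suppose it is. Take $\ell=2ghpN$, take $\Sigma$ from Proposition \ref{model}, and take $(K,\alpha,P)$ from Proposition \ref{test}. After an extension of degree prime to $p$, we obtain $\alpha(t)$ and $P(t)$. By \ref{gauss}, $K$ is still a Gauss field, and the system of $(\alpha,P)$ is still versal.

Represent $\alpha(t)$ by $\xi\in K_2(K(t))$. Write $\omega(t)=(p/h)\dl\xi$ in the basis formed from the $\dl x_i$ and $\dl t$. We can write $\xi=\xi_0+\{t,\phi\}$, where $\phi$ is a unit at $0$ and $\xi_0$ is a sum of symbols of units at $0$. Since $\alpha(t)$ is unramified at $0$, the value $\phi(0)$ is an $h$-th power, and $\xi_0(0)$ represents $\alpha$.

So the coefficients of $\omega(t)$ are regular at $0$. Their values there are integral and reduce to the coefficients of the form $\bar\omega\ne0$ of $\alpha$, with no term in $\dl t$. The same argument applies at $\infty$, where the values reduce to zero because $\alpha(\infty)=0$.

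Next we choose a single affine open $\cU\subset\cJ$ for all the norms $|\cdot|_c$. Embed $\cJ$ in a projective space over $O$. Write the Chow form of the image of $P(t)$ as $\sum_iC_it^i$, where the $C_i$ are forms over $K$ on the dual space and $C_0\ne0$. Since $\kappa$ is infinite, there is a hyperplane over $O$ at which every $C_i$ attains its Gauss norm. By Gauss's lemma, no point of $P(0)$ reduces into this hyperplane, and no point of $P(t)$ does so over any $K_c$. Let $\cU$ be its complement.

Using fixed sections over $\cU$, the construction of \ref{cycles} gives functions $e_j(t)\in K(t)$. They are regular at $0$, with values $e_j(P)$.

Apply Lemma \ref{path} to the $e_j(t)$ and the coefficients of $\omega(t)$. For some $c$ they are all integral in $K_c$, and their reductions are not all constant. The reduced form and functions are regular at $\tau=0$, and restrict there to the versal system of $(\alpha,P)$. In particular $\alpha(t)$ is admissible over $K_c$, and $d\bar e_1\wedge d\bar e_2\ne0$.

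By Proposition \ref{structure}, the reductions form a system over $\overline K(\tau)$. By Theorem \ref{rigid}, they are constant. This is a contradiction.
\end{proof}

\begin{say}
\emph{Proof of Theorem \ref{main} and Corollary \ref{cor}.}
By Lemma \ref{exist}, every very general complex curve in the stated range becomes a special curve under some field isomorphism $\mathbb C\cong k$. The same holds for some curves defined over $\overline{\mathbb Q}$. Being special does not depend on $n$ or $L$, so Theorem \ref{main} follows from Theorem \ref{special}. For the corollary, take $p$ to be the least prime factor of $h$, and use Theorem \ref{ks} when $h=1$. \qed
\end{say}

\begin{rem}
Under the hypotheses of Theorem \ref{main}, the moduli space of all semistable bundles of rank $n$ and degree $d$ is not stably birational to the Jacobian. Such an equivalence would be compatible with the Albanese maps, and would make the general fibre $\cM(n,L)$ of the determinant stably rational.
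\end{rem}

\begin{rem}
One would like a single genus $g_0$ such that, on a very general curve of genus $g\ge g_0$, the space $\cM(n,L)$ is stably rational exactly when $h=1$. We have not proved this. Theorem \ref{main} says nothing for $g\le20$, or when every prime factor of $h$ exceeds $g/4-1$. The dependence on $p$ enters in Step 5 of the proof of Theorem \ref{rigid}: the estimate at a simple zero of $\omega$ needs $2p$ functions $e_j$, and our construction supplies at most $g$ of them.
\end{rem}

\section*{References}
\begingroup\parindent=0pt\parskip=3pt

[{\bf BB}] M. Bolognesi, S. Brivio, Coherent systems and modular subvarieties of $SU_C(r)$, arXiv:1109.5467.

[{\bf FR}] M. Florence, Z. Reichstein, The rationality problem for forms of $\overline{M}_{0,n}$, arXiv:1709.05698.

[{\bf HL}] Y. Hu, W.-P. Li, Birational models of the moduli spaces of stable vector bundles over curves, arXiv:alg-geom/9704002.

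[{\bf Ka}] K. Kato, Swan conductors for characters of degree one in the imperfect residue field case, {\it Contemp. Math.} {\bf 83} (1989), 101--131.

[{\bf KN}] T. Kimura, H. Niitsuma, On Kunz's conjecture, {\it J. Math. Soc. Japan} {\bf 34} (1982), 371--378.

[{\bf KS}] A. King, A. Schofield, Rationality of moduli of vector bundles on curves, {\it Indag. Math.} {\bf 10} (1999), 519--535.

[{\bf K1}] J. Koll\'ar, Nonrational hypersurfaces, {\it J. Amer. Math. Soc.} {\bf 8} (1995), 241--249.

[{\bf K2}] J. Koll\'ar, Specialization of zero cycles, {\it Publ. RIMS} {\bf 40} (2004), 689--708.

[{\bf LT}] J. Lubin, J. Tate, Formal complex multiplication in local fields, {\it Ann. of Math.} {\bf 81} (1965), 380--387.

[{\bf Me}] A. Merkurjev, Versal torsors and retracts, {\it Transform. Groups} {\bf 25} (2020).

[{\bf MS}] A. Merkurjev, A. Suslin, $K$-cohomology of Severi--Brauer varieties and the norm residue homomorphism, {\it Izv. Akad. Nauk SSSR Ser. Mat.} {\bf 46} (1982), 1011--1046.

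[{\bf NR}] M. S. Narasimhan, S. Ramanan, Moduli of vector bundles on a compact Riemann surface, {\it Ann. of Math.} {\bf 89} (1969), 14--51.

[{\bf O}] T. Oda, The first de Rham cohomology group and Dieudonn\'e modules, {\it Ann. Sci. \'Ecole Norm. Sup.} {\bf 2} (1969), 63--135.

[{\bf OU}] F. Oort, K. Ueno, Principally polarized abelian varieties of dimension two or three are Jacobian varieties, {\it J. Fac. Sci. Univ. Tokyo} {\bf 20} (1973), 377--381.

[{\bf R}] Z. Rosengarten, Permawound unipotent groups, arXiv:2303.15605.

[{\bf S}] J.-P. Serre, Quelques propri\'et\'es des vari\'et\'es ab\'eliennes en caract\'eristique $p$, {\it Amer. J. Math.} {\bf 80} (1958), 715--739.

[{\bf T}] B. Totaro, Hypersurfaces that are not stably rational, {\it J. Amer. Math. Soc.} {\bf 29} (2016), 883--891.

\endgroup
\end{document}
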